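\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\argmin}{arg\,min}

\title{Decoding Gaussian codes beyond linear programming\\ with second-order $\ell_0$ relaxations}
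\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the recovery of a vector of $\R^n$ from $m=O(n)$ Gaussian linear measurements, a fraction $\rho$ of which are altered by an adversary who knows the matrix. Recovery is possible for every $\rho<1/2$, but Dwork, McSherry and Talwar showed in 2007 that linear programming stops at $\rho_1\approx0.239$. We prove that this is not the limit of efficient decoding. For every $\rho$ below an explicit constant $\rho_2\approx0.312$, we give a deterministic polynomial-time decoder that corrects all error patterns and is stable under dense noise. We also prove that, above the same constant, polynomials of degree $o(n)$ in the entries of the matrix cannot tell a suitably corrupted codeword from noise. Thus $\rho_2$ is the sharp threshold in the low-degree sense. Both results come from a second-order relaxation of $\ell_0$, whose optimal generating function we determine exactly. As a consequence, for Gaussian matrices with aspect ratio close to one, all sparse vectors can be recovered efficiently beyond the strong threshold of basis pursuit.
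\end{abstract}

\section{Introduction}\label{sec:intro}

Let $G\in\R^{m\times n}$ have independent standard Gaussian entries, and denote its rows by $g_1,\dots,g_m$. We want to recover a vector $x^*\in\R^n$ from
\begin{equation}\label{eq:model}
y=Gx^*+e+\varepsilon,\qquad \|e\|_0\le\rho m,\qquad \|\varepsilon\|_\infty\le\nu,
\end{equation}
where $\|\cdot\|_0$ counts nonzero entries. The message $x^*$, the gross errors $e$ and the noise $\varepsilon$ are arbitrary, and may be chosen after seeing $G$. We are mainly interested in codes of constant rate, $m=O(n)$. This is the error correction problem of Cand\`es and Tao \cite{CT05}. In statistical terms, it is linear regression with adversarially corrupted responses. If $\nu=0$, $\rho<1/2$ and $m/n$ is large enough, then $x^*$ is the only solution of
\begin{equation}\label{eq:J0}
\min_{x\in\R^n}\ \|y-Gx\|_0 .
\end{equation}

The standard tractable substitute for \eqref{eq:J0} is the linear program $\min_x\|y-Gx\|_1$, which corrects a constant fraction of errors \cite{CT05,CRTV05,Donoho06}. Dwork, McSherry and Talwar \cite{DMT07} found its exact limit,
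$$
\rho_1:=\Pr\big(|Z|>\sqrt{2\log2}\,\big)\approx0.239,\qquad Z\sim N(0,1).
$$
For $\rho<\rho_1$ and $m/n$ large, the linear program corrects all error patterns with high probability. For $\rho>\rho_1$ it fails on some of them, however large $m/n$ is. This leaves the following question.

\begin{quote}
\emph{Can a polynomial-time algorithm decode Gaussian codes of constant rate beyond $\rho_1$? If so, where in the interval $(\rho_1,1/2]$ does efficient decoding stop?}
\end{quote}

To our knowledge, $\rho_1$ has remained the best guarantee in this setting. Karmalkar and Price \cite{KP19} extended it to sparse messages. Global minimizers of the $\ell_p$ loss tolerate a fraction that tends to $1/2$ as $p\to0$ \cite{WXT11}, but no efficient way of computing them is known. Hard thresholding and reweighted least squares have been analyzed for smaller fractions of errors \cite{BJK15,MGJK19}. Reweighted $\ell_1$ minimization improves on $\ell_1$ for some random signals drawn independently of the matrix \cite{KXAH15}, which excludes the adversary in \eqref{eq:model}. Larger fractions can be handled with specially designed matrices \cite{DY08}. They can also be handled by sum-of-squares methods for list-decodable regression \cite{KKK19,RY20}, which use polynomially more than $n$ observations.

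A related work is the landscape analysis of Chirinos-Rodr\'iguez, F\'evotte and Soubies \cite{CFS25} for the $\ell_0$-Bregman relaxation (B-rex) of \cite{ECS24}. In that framework, $\ell_0$ is relaxed through its minorants of the form ``affine function minus $\Psi$'', and the generating function $\Psi$ is fitted to the problem at hand. A restricted lower bound on the data term then isolates the sparse solution. The work \cite{CFS25} concerns sparse Gaussian and Poisson regression, and considers neither adversarial errors nor the cost of finding the solution. We use none of its theorems, but our relaxation resembles B-rex, with two differences. We fit $\Psi$ to the law of the entries of a codeword, and we replace affine functions by quadratic ones. The second difference is necessary: with affine functions, the best choice of $\Psi$ gives exactly $\rho_1$.

\medskip
\textbf{Contributions and outline.} In Section~\ref{sec:relax}, we define relaxations of order one and two, and we find an optimal one of order two. It determines a constant $\rho_2\approx0.312$. In Section~\ref{sec:landscape}, we bound the relaxed objective from below by a quadratic function on each sphere, and deduce that a bounded number of computable directions always contains one that points towards $x^*$. Section~\ref{sec:truth} contains the two main results.
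\begin{enumerate}
\item For every $\rho<\rho_2$ and $m\ge C(\rho)n$, a deterministic polynomial-time algorithm solves all instances of \eqref{eq:model}, with high probability over $G$ (Theorem~\ref{thm:main}). Its error is $O(\nu)$, and recovery is exact when $\nu=0$.
\item For every $\rho>\rho_2$, there is a distribution of corrupted codewords that polynomials of degree $o(n^3/m^2)$ in $G$ cannot distinguish from a vector independent of $G$, even if their coefficients are arbitrary functions of $y$ (Theorem~\ref{thm:hard}). Any decoder would distinguish the two.
\end{enumerate}
The first result answers the first half of the question unconditionally. The second answers the other half within the low-degree model \cite{KWB22}. It is not a lower bound against all polynomial-time algorithms. Section~\ref{sec:applications} treats the two examples below, and the longer proofs are collected in Section~\ref{sec:proofs}.

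Several of our tools come from learning theory and statistics. Improving a regression vector step by step from moments of the residuals is the moment descent of Li and Liang \cite{LL18}. Eigenvectors of a covariance matrix filtered by the size of the labels are used in \cite{CFL17,CM20}. The observation that such moment matrices have few large eigenvalues, so that one can search among the eigenvectors, is used in \cite{DKKTZ21}. We compare candidates by a quantile of their residuals, as proposed by Rousseeuw \cite{Rou84}. Lower bounds from matching conditional moments appear in \cite{DKPPS21,DPLB24}, and a duality between moment matching and polynomial approximation is central to \cite{DKPZ21}. What is new here is the extremal problem for \eqref{eq:model}, its exact solution, and a decoder that attains its value for all error patterns with $m=O(n)$.

\medskip
\textbf{Examples.} Two familiar problems are instances of \eqref{eq:model}.

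\begin{example}[Compressed sensing]\label{ex:CS}
Let $A\in\R^{(m-n)\times m}$ be Gaussian, and suppose that we observe $A\xi$ with $\|\xi\|_0\le\rho m$. If the columns of $G$ span $\ker A$, then any solution of $Ay=A\xi$ has the form $y=Gx^*+\xi$. Basis pursuit for $A$ is the linear program above for $G$. The largest $\rho$ for which it recovers every $\xi$ is called its strong threshold, and it is at most $\rho_1$ for all aspect ratios \cite{DMT07}.
\end{example}

\begin{example}[Reconstruction of a database]\label{ex:DB}
Let $x^*\in\{0,1\}^n$ be a database, and let $y_i$ be the answer of a privacy mechanism to the random query $\ip{g_i}{x^*}$. By \cite{DMT07}, almost all of $x^*$ can be reconstructed efficiently from $O(n)$ queries if a fixed fraction larger than $1-\rho_1\approx0.761$ of the answers have error $o(\sqrt n)$.
\end{example}

\textbf{Notation, definitions and assumptions.} Throughout, $Z$ is a standard Gaussian variable and $\varphi$ is its density. We omit $dz$ in integrals, and often use
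\begin{equation}\label{eq:prim}
\varphi'(z)=-z\varphi(z),\qquad (z\varphi(z))'=(1-z^2)\varphi(z).
\end{equation}
We write $t_+=\max\{t,0\}$, and $|t|_0=1$ if $t\ne0$ and $|0|_0=0$. The symbol $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_F$ is the Frobenius norm. An $R$-frame is a matrix $W\in\R^{n\times R}$ with orthonormal columns. An index $i$ is \emph{clean} if $e_i=0$. The letter $C$ denotes absolute constants. Running times count arithmetic operations, and the eigendecomposition of a symmetric $n\times n$ matrix is charged $O(n^3)$.

\section{Higher-order relaxations of the $\ell_0$ pseudo-norm}\label{sec:relax}

\subsection{B-rex and polynomial minorants}

Given a convex function $\Psi$ with Bregman divergence $D_\Psi$, B-rex is the supremum of the functions $\tau-D_\Psi(\cdot,z')$ that lie below $\lambda|\cdot|_0$ \cite{ECS24,CFS25}. Each of them is an affine function minus $\Psi$. In problem \eqref{eq:J0}, the function to be relaxed is $z\mapsto|y-z|_0$, where $y$ is an observation and $z$ is an entry of a codeword. We select one minorant for each $y$, and use the same $\Psi$ for all of them. The average of $\Psi$ over the entries of $Gu$ hardly depends on the unit vector $u$. For this reason, $\Psi$ need not be convex.

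\begin{definition}\label{def:relax}
A \emph{relaxation of order $k$} consists of a number $\lambda>0$, a Lipschitz function $\Psi\colon\R\to\R$, and polynomials $(P_y)_{y\in\R}$ of degree at most $k$, whose coefficients are bounded measurable functions of $y$, such that $\E P_y(Z)=0$ for all $y$ and
\begin{equation}\label{eq:minorant}
B_\Psi(y,z):=\lambda-P_y(z)-\Psi(z)\le\lambda|y-z|_0\qquad\text{for all }y,z\in\R.
\end{equation}
Its \emph{level} is $1-\E\Psi(Z)/\lambda$.
\end{definition}

The level is the fraction of errors that the relaxation will allow us to correct. It is limited by the following strategies of the adversary.

\begin{definition}
A pair $(Y,Z)$ of real random variables, with $Z\sim N(0,1)$, is \emph{$k$-blind} if $\E[Z^j\mid Y]=\E Z^j$ for $j=1,\dots,k$.
\end{definition}

\begin{proposition}\label{prop:weak}
The level of any relaxation of order $k$ is at most $\Pr(Y\ne Z)$, for any $k$-blind pair $(Y,Z)$.
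\end{proposition}
\begin{proof}
Conditioning on $Y$ gives $\E P_Y(Z)=0$. Now take expectations in \eqref{eq:minorant}.
\end{proof}

\begin{proposition}\label{prop:first}
The largest level of a relaxation of order one is $\rho_1$.
\end{proposition}
\begin{proof}
Let $b_1=\sqrt{2\log2}$, so that $\int_0^{b_1}z\varphi=\int_{b_1}^\infty z\varphi$. The choice $\lambda=2b_1$, $P_y(z)=\sign(y)z$ and $\Psi(z)=\max\{|z|,\lambda-|z|\}$ satisfies \eqref{eq:minorant}, and $\E\Psi(Z)=\lambda(1-\rho_1)$.

Conversely, set $Y=Z$ if $|Z|\le b_1$. Otherwise, set $Y=-\sign(Z)Y'$, where $Y'$ is independent of $Z$ and has density proportional to $y\varphi(y)$ on $[0,b_1]$. The same identity gives $\E[Z\mid Y]=0$, and $\Pr(Y\ne Z)=\rho_1$. We conclude by Proposition~\ref{prop:weak}.
\end{proof}

\subsection{The optimal relaxation of order two}

Our construction depends on three numbers.

\begin{lemma}\label{lem:param}
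There exist $c\in(1.28,1.30)$, $b\in(1.03,1.04)$ and $\ell\in(0,0.01)$ such that, with $\sigma:=c-1/c$ and $H:=[\sigma/2-\ell,\sigma/2+\ell]$,
\begin{align}
\int_{H\cup[1/c,c]}(1-z^2)\varphi&=0,\label{eq:E1}\\
\int_{H\cup[b,c]}z\varphi&=\int_{1/c}^bz\varphi,\label{eq:E2}\\
2\sigma b&=1+\sigma^2/4-\ell^2.\label{eq:E3}
\end{align}
Moreover, the number
\begin{equation}\label{eq:rho2}
\rho_2:=\Pr\big(|Z|\in H\cup(b,\infty)\big)
\end{equation}
satisfies $0.307<\rho_2<0.316$.
\end{lemma}

The proof is in Section~\ref{proof:param}. Solving the system numerically gives $c\approx1.291$, $b\approx1.034$, $\ell\approx0.007$ and $\rho_2\approx0.312$. Our proofs use only the enclosures obtained in Section~\ref{proof:param}. We fix such a solution, and define
$$
U(z):=(1+\sigma|z|-z^2)_+,\qquad V(z):=(z^2+\sigma|z|-1)_+ .
$$
Note that $U(z)>0$ exactly when $|z|<c$, and $V(z)>0$ exactly when $|z|>1/c$. For the rest of the paper,
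\begin{equation}\label{eq:relax2}
\lambda:=2\sigma b,\qquad
P_y(z):=\mathbf 1_{\{|y|>1/c\}}\big(z^2+\sigma\sign(y)z-1\big),\qquad
\Psi:=\max\{U,\lambda-V\}.
\end{equation}
We have $\sigma<1<\lambda$. The function $\Psi$ is nonnegative and $4$-Lipschitz, and it vanishes outside $[-c,c]$.

\begin{theorem}\label{thm:second}
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Formula \eqref{eq:relax2} defines a relaxation of order two with level $\rho_2$.
\item There is a $2$-blind pair $(Y,Z)$ such that $\Pr(Y\ne Z)=\rho_2$ and $Y$ has a density.
\end{enumerate}
Consequently, $\rho_2$ is the largest level of a relaxation of order two, and
$$
\rho_2=\min\big\{\Pr(Y\ne Z)\ :\ Z\sim N(0,1),\ \E[Z\mid Y]=0,\ \E[Z^2\mid Y]=1\big\}.
$$
\end{theorem}

The proof is in Section~\ref{proof:second}. The last formula shows that $\rho_2$ does not depend on the solution chosen in Lemma~\ref{lem:param}. Part (i) leads to the decoder, and part (ii) to the lower bound.

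\section{Optimization landscape analysis}\label{sec:landscape}

Fix $\rho\in[0,\rho_2)$ and set
\begin{equation}\label{eq:constants}
\gamma:=\rho_2-\rho,\qquad\eta:=\frac\gamma{40},\qquad R:=\big\lceil(24/\gamma)^2\big\rceil,\qquad\kappa:=\frac{\gamma}{24R}.
\end{equation}

\subsection{Conditions on the matrix}

The analysis uses four properties of $G$. None of them involves $y$, which is why the guarantees hold for all error patterns at once.

\begin{assumption}\label{ass:G}
For every unit vector $u\in\R^n$ and every $R$-frame $W$,
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item\label{A1} $\|Gu\|\le2\sqrt m$;
\item\label{A2} $\frac1m\sum_i\Psi(\ip{g_i}u)\le\lambda(1-\rho_2)+\gamma/4$;
\item\label{A3} fewer than $m/4$ indices satisfy $|\ip{g_i}u|\le1/8$;
\item\label{A4} $\frac1m\sum_i\big(\|W^Tg_i\|-\sqrt R\big)^2\le4$ (this is vacuous if $n<R$).
\end{enumerate}
\end{assumption}

\begin{proposition}\label{prop:gauss}
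If $m\ge C\gamma^{-2}\log(1/\gamma)\,n$, then with probability at least $1-Ce^{-\gamma^2m/C}$, Assumption~\ref{ass:G} holds for the Gaussian matrix $G$. On the same event, it holds for every $G'\in\R^{m\times n}$ that has the same range as $G$ and satisfies $G'^TG'=m\,\Id$.
\end{proposition}

The proof, in Section~\ref{proof:gauss}, is a standard net argument.

\subsection{The relaxed objective on a sphere}

Let $x$ be a current estimate, with residual $r=y-Gx$, and let $s>0$ be a guess for its distance to $x^*$. For a unit vector $u$, define
$$
J_\Psi(u):=\frac1m\sum_{i=1}^mB_\Psi\big(r_i/s,\ip{g_i}u\big).
$$
By \eqref{eq:minorant}, $J_\Psi(u)\le\frac\lambda m\|y-G(x+su)\|_0$. Thus $J_\Psi$ relaxes \eqref{eq:J0} on the sphere of radius $s$ around $x$. Let $T:=\{i:|r_i|>s/c\}$ and
\begin{equation}\label{eq:vM}
v:=\frac1m\sum_{i\in T}\sign(r_i)g_i,\qquad M:=\frac1m\sum_{i\in T}(g_ig_i^T-\Id).
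\end{equation}
Then \eqref{eq:relax2} and Assumption~\ref{ass:G}\ref{A2} give, for all unit vectors $u$,
\begin{equation}\label{eq:quadratic}
J_\Psi(u)\ge\lambda\rho_2-\frac\gamma4-\sigma\ip vu-u^TMu .
\end{equation}
So $J_\Psi$ can be much smaller than $\lambda\rho_2$ only where an explicit quadratic function is large.

Let $w_1,\dots,w_{\min\{R,n\}}$ be orthonormal eigenvectors for the largest eigenvalues of $M$. Let $\cW(x,s)$ consist of the vectors $\pm w_j$, together with $\pm v/\|v\|$ if $v\ne0$.

\begin{theorem}\label{thm:landscape}
Let Assumption~\ref{ass:G} hold and let $y$ satisfy \eqref{eq:model}. Let $x\ne x^*$, $d:=\|x^*-x\|$ and $u^*:=(x^*-x)/d$. If $\nu\le\eta d$ and $d\le s\le(1+\eta)d$, then
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $J_\Psi(u^*)\le\lambda\rho+5\eta$;
\item for every unit vector $u$ with $J_\Psi(u)\le\lambda\rho+5\eta$, some $w\in\cW(x,s)$ satisfies $\ip wu\ge\kappa$.
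\end{enumerate}
In particular, there is $w\in\cW(x,s)$ such that
\begin{equation}\label{eq:progress}
\|x+\kappa sw-x^*\|^2\le(1-\kappa^2/2)\,d^2 .
\end{equation}
\end{theorem}

The proof is in Section~\ref{proof:landscape}. The adversary can create misleading eigenvectors of $M$, for instance by making the corrupted entries agree with another codeword. The theorem shows that it cannot create enough of them to hide $u^*$.

\subsection{Isolation of the sparse residual}

Theorem~\ref{thm:landscape} does not tell us which direction is the right one. To decide, we use the fact that $x^*$ is isolated: no distant point has a nearly sparse residual. Let $Q(x)$ be the $\lceil2m/3\rceil$-th smallest of the numbers $|y_i-\ip{g_i}x|$.

\begin{proposition}\label{prop:isolation}
Let Assumption~\ref{ass:G} hold and let $y$ satisfy \eqref{eq:model}. Then, for all $x\in\R^n$,
$$
Q(x)\le\nu+16\|x-x^*\|\qquad\text{and}\qquad\|x-x^*\|\le8\big(Q(x)+\nu\big).
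$$
\end{proposition}
\begin{proof}
Write $x^*-x=du$ with $d\ge0$ and $\|u\|=1$. By Assumption~\ref{ass:G}\ref{A1}, at most $m/64$ indices satisfy $|\ip{g_i}u|>16$. Since $1-0.316-1/64>2/3$, at least $2m/3$ indices are clean and satisfy $|\ip{g_i}u|\le16$. This gives the first inequality.

Next, at least $(2/3-\rho)m>m/4$ clean indices satisfy $|y_i-\ip{g_i}x|\le Q(x)$. For each of them, $d|\ip{g_i}u|\le Q(x)+\nu$. By Assumption~\ref{ass:G}\ref{A3}, one of them has $|\ip{g_i}u|>1/8$.
\end{proof}

\section{Towards the ground truth}\label{sec:truth}

\subsection{Efficient decoding below $\rho_2$}

The quantile $Q$ measures the distance to $x^*$ only up to a constant factor. We therefore take a bounded number of steps in all candidate directions before comparing the results. Define the set of moves from $x$ by
$$
\cN(x):=\{x\}\cup\Big\{x+\kappa sw\ :\ s=\frac{(1+\eta)^jQ(x)}{17},\ \ 0\le j\le\Big\lceil\frac{\log153}{\log(1+\eta)}\Big\rceil,\ \ w\in\cW(x,s)\Big\},
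$$
with $\cN(x):=\{x\}$ if $Q(x)=0$. Let $\cN^K(x)$ be the set of points reachable from $x$ in $K:=\lceil24/\kappa^2\rceil$ moves. The decoder is
\begin{equation}\label{eq:algo}
x_0:=0,\qquad x_{t+1}\in\argmin_{x\in\cN^K(x_t)}Q(x).
\end{equation}
Its inputs are $G$, $y$ and $\rho$. It does not need to know $\nu$.

\begin{theorem}\label{thm:main}
Let $0\le\rho<\rho_2$, $\gamma=\rho_2-\rho$ and $m\ge C\gamma^{-2}\log(1/\gamma)\,n$. With probability at least $1-Ce^{-\gamma^2m/C}$ over $G$, and more generally whenever Assumption~\ref{ass:G} holds, the following is true for all $x^*$, $e$, $\varepsilon$ and $\nu$ as in \eqref{eq:model}.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item Each iteration of \eqref{eq:algo} costs $O_\gamma(mn^2)$ operations, and for all $t\ge0$,
\begin{equation}\label{eq:rate}
\|x_t-x^*\|\le2^{7-t}\|x^*\|+C\nu/\gamma .
\end{equation}
\item Suppose that $\nu=0$, and let $e_{\min}$ be the smallest nonzero $|e_i|$, with $e_{\min}=\infty$ if $e=0$. As soon as $2^t>2^9\sqrt m\,\|x^*\|/e_{\min}$, the $\lceil2m/3\rceil$ equations $\ip{g_i}x=y_i$ with the smallest residuals at $x_t$ have $x^*$ as their unique solution.
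\end{enumerate}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:gauss}, it suffices to work under Assumption~\ref{ass:G}. The size of $\cN^K(x)$ is bounded in terms of $\gamma$ alone. Each set $\cW(x,s)$ and each value of $Q$ is computed in $O(mn^2)$ operations. This gives the cost.

Let $x$ be a point with $d:=\|x-x^*\|>\nu/\eta$. Since $\eta<0.01$, Proposition~\ref{prop:isolation} gives $Q(x)/17\le d\le9Q(x)$. Hence one of the scales $s$ used in $\cN(x)$ lies in $[d,(1+\eta)d]$, and $\cN(x)$ contains a point satisfying \eqref{eq:progress}.

Starting from $x_t$, we make such a move whenever the distance to $x^*$ exceeds $\nu/\eta$, and stay in place otherwise. As $(1-\kappa^2/2)^{K/2}\le e^{-6}<1/256$, we reach a point $x'\in\cN^K(x_t)$ with
$$
\|x'-x^*\|\le\frac\nu\eta+\frac{\|x_t-x^*\|}{256}.
$$
The two inequalities of Proposition~\ref{prop:isolation} now give
$$
Q(x_{t+1})\le Q(x')\le\nu+\frac{16\nu}\eta+\frac{Q(x_t)+\nu}2 .
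$$
By induction, $Q(x_t)\le2^{-t}Q(0)+(3+32/\eta)\nu$. Since $Q(0)\le\nu+16\|x^*\|$ and $\|x_t-x^*\|\le8(Q(x_t)+\nu)$, we obtain \eqref{eq:rate}.

In case (ii), \eqref{eq:rate} and Assumption~\ref{ass:G}\ref{A1} give $\|G(x_t-x^*)\|_\infty<e_{\min}/2$. So every clean residual is smaller in absolute value than every corrupted one, and the selected equations are clean. By Assumption~\ref{ass:G}\ref{A3}, their rows span $\R^n$.
\end{proof}

\begin{remark}
For rational data, the number of iterations in (ii) is polynomial in the length of the input, by Cramer's rule. The exponents in the cost do not depend on $\rho$. However, the constant in $O_\gamma(\cdot)$ is exponential in a power of $1/\gamma$. We have not tried to optimize it, and we do not claim that \eqref{eq:algo} is practical.
\end{remark}

\subsection{A low-degree barrier above $\rho_2$}

Let $(Y,Z)$ be the pair given by Theorem~\ref{thm:second}(ii). We consider two laws for $(G,y)$. Under both of them, $G$ is a standard Gaussian matrix.
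\begin{itemize}
\item Under $\PP$, the message $x^*$ is uniform on the unit sphere and independent of $G$. Each $y_i$ is then drawn independently from the law of $Y$ given $Z=\ip{g_i}{x^*}$.
\item Under $\QQ$, the $y_i$ are independent copies of $Y$, independent of $G$.
\end{itemize}
Under $\PP$, the number of corrupted entries is binomial with parameters $m$ and $\rho_2$. So, for any fixed $\rho>\rho_2$, the vector $y$ satisfies \eqref{eq:model} with $\nu=0$, with probability $1-o(1)$.

\begin{theorem}\label{thm:hard}
Let $m\ge n$ and $D\ge1$ satisfy $\theta:=3(m^2D/n^3)^{1/6}\le1/2$. Let $f(G,y)$ be a polynomial of degree at most $D$ in the entries of $G$, whose coefficients are arbitrary square-integrable functions of $y$. Then
$$
\big|\E_\PP f-\E_\QQ f\big|\le\sqrt2\,\theta^2\sqrt{\Var_\QQ f}.
$$
\end{theorem}

Once the pair $(Y,Z)$ is available, this follows from the Hermite computation for single-index models of generative exponent at least three \cite{DPLB24}. We include it in Section~\ref{proof:hard}. The next statement shows that even approximate decoding is at least as hard as this testing problem.

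\begin{proposition}\label{prop:test}
There is an absolute constant $\tau>0$ with the following property. Suppose that, under $\PP$ with $m$ rows, a decoder returns $\hat x$ such that $\|\hat x-x^*\|\le\tau/10$ with probability $1-o(1)$ as $m\to\infty$. Then one call to the decoder and $O(mn)$ further operations distinguish $\PP$ from $\QQ$ with $2m$ rows, with error probability $o(1)$.
\end{proposition}
\begin{proof}
Since $Y$ has a density, we can choose $\tau$ with $\sup_a\Pr(|Y-a|\le\tau)\le1/2$. Run the decoder on the first $m$ rows, and count the remaining rows for which $|y_i-\ip{g_i}{\hat x}|\le\tau$. These events are independent given $\hat x$ and, under $\PP$, given also $x^*$. Under $\QQ$, each has probability at most $1/2$. Under $\PP$, if the decoder succeeds, each has probability at least $1-\rho_2-\Pr(|Z|>10)>2/3$. By Hoeffding's inequality, it suffices to compare the count with $7m/12$.
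\end{proof}

\begin{remark}[On the meaning of the barrier]
If $m=O(n)$, Theorem~\ref{thm:hard} rules out all degrees $D=o(n)$. If $m\le n^{3/2-\delta}$, it rules out all degrees $D=o(n^{2\delta})$. Bounds of this kind are the usual evidence that a problem requires time $\exp(D^{1-o(1)})$ \cite{KWB22}. They are not a proof of it, and lattice reduction circumvents them in some noiseless problems \cite{ZSWB22}. Extending Theorem~\ref{thm:hard} to all polynomial-time algorithms, under a standard hardness assumption, remains open.
\end{remark}

\section{Applications}\label{sec:applications}

In this section, $\rho$, $\gamma$, $m$ and $n$ are as in Theorem~\ref{thm:main}. Both corollaries hold with probability at least $1-Ce^{-\gamma^2m/C}$ over the matrix.

\subsection{Compressed sensing}

We return to Example~\ref{ex:CS}. For $\xi\in\R^m$, let $\nu(\xi)$ be the $(\lfloor\rho m\rfloor+1)$-th largest of the numbers $|\xi_i|$. It vanishes when $\|\xi\|_0\le\rho m$.

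\begin{corollary}\label{cor:CS}
Let $A\in\R^{(m-n)\times m}$ be a standard Gaussian matrix. For every $\xi\in\R^m$ and $t\ge1$, one can compute from $A$ and $A\xi$, in $O_\gamma(tm^3)$ operations, a vector $\xi_t$ such that
$$
\|\xi_t-\xi\|\le2^{7-t}\|\xi\|+C\sqrt m\,\nu(\xi)/\gamma .
$$
\end{corollary}
\begin{proof}
Let the columns of $G/\sqrt m$ be an orthonormal basis of $\ker A$. This kernel has the same law as the range of an $m\times n$ Gaussian matrix. By Proposition~\ref{prop:gauss}, $G$ satisfies Assumption~\ref{ass:G}. The least-norm solution $y$ of $Ay=A\xi$ equals $Gx^*+\xi$, where $-Gx^*$ is the orthogonal projection of $\xi$ on $\ker A$. Hence $\sqrt m\|x^*\|\le\|\xi\|$, and \eqref{eq:model} holds with $\nu=\nu(\xi)$. Set $\xi_t:=y-Gx_t$. Then $\|\xi_t-\xi\|=\sqrt m\|x_t-x^*\|$, and we apply \eqref{eq:rate}.
\end{proof}

Taking $\rho\in(\rho_1,\rho_2)$, we see that for every fixed aspect ratio $1-n/m$ close enough to one, the strong threshold of basis pursuit is strictly smaller than that of polynomial-time algorithms. We do not know whether this holds for all aspect ratios.

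\subsection{Reconstruction of a database}

In Example~\ref{ex:DB}, the required fraction of accurate answers drops from about $0.761$ to $1-\rho_2\approx0.688$, with queries of the same kind.

\begin{corollary}\label{cor:DB}
Let $x^*\in\{0,1\}^n$, and suppose that $|y_i-\ip{g_i}{x^*}|\le\nu$ for at least $(1-\rho)m$ indices. Then all but $C\nu^2/\gamma^2$ entries of $x^*$ can be recovered in $O_\gamma(mn^2\log(2n))$ operations.
\end{corollary}
\begin{proof}
Take $t=\lceil\log_2n\rceil+10$ and round the entries of $x_t$ to $\{0,1\}$. The number of wrong entries is an integer, and by \eqref{eq:rate} it is at most $4\|x_t-x^*\|^2\le1/8+C\nu^2/\gamma^2$.
\end{proof}

\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Section~\ref{sec:relax}}

For $a\ge1$, define
$$
S(a):=\varphi(a)+\varphi(1/a),\qquad F(a):=\int_{1/a}^a(z^2-1)\varphi=\frac{\varphi(1/a)}a-a\varphi(a).
$$

\begin{lemma}\label{lem:monotone}
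On $[1,2]$, the function $S$ is decreasing and the function $F$ is increasing.
\end{lemma}
\begin{proof}
We have $S'(a)=a^{-3}\varphi(1/a)-a\varphi(a)$ and $F'(a)=-(a-1/a)S'(a)$. With $q=2\log a$, the inequality $S'(a)<0$ is equivalent to $\sinh q<2q$. This holds for $0<q\le\log4$, because $\sinh(q)/q$ is increasing and $\sinh(\log4)=15/8<2\log4$.
\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:param}}\label{proof:param}

By \eqref{eq:prim}, equations \eqref{eq:E1} and \eqref{eq:E2} can be written as
\begin{equation}\label{eq:E12}
\int_H(1-z^2)\varphi=F(c),\qquad2\varphi(b)=S(c)-\int_Hz\varphi .
\end{equation}
We solve them for each $c\in[1.28,1.30]$, and then choose $c$ so that \eqref{eq:E3} holds. To five decimal places,
$$
F(1.28)=0.00462,\quad F(1.30)=0.00551,\quad S(1.28)=0.46987,\quad S(1.30)=0.46814 .
$$
By Lemma~\ref{lem:monotone}, $F(c)\in[0.0046,0.0056]$ and $S(c)\in[0.4681,0.4699]$ on the whole interval. Also, $\sigma\in[0.498,0.531]$.

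If $\ell\le0.01$, then $H\subset[0.23,0.28]$, where $(1-z^2)\varphi(z)>0.35$. Thus $\int_H(1-z^2)\varphi$ increases strictly from $0$ to more than $0.007$ as $\ell$ goes from $0$ to $0.01$. The first equation in \eqref{eq:E12} therefore has a unique solution $\ell\in(0,0.01)$, which is continuous in $c$. Since $z/(1-z^2)\in[0.24,0.31]$ and $1-z^2\in[0.92,1]$ on $H$, we get
\begin{equation}\label{eq:Hbounds}
\int_H(1-z^2)\varphi\ge0.0046,\qquad0.0011\le\int_Hz\varphi\le0.0018,\qquad0.0046\le\int_H\varphi\le0.0061 .
\end{equation}
The second equation in \eqref{eq:E12} now prescribes a value $\varphi(b)\in[0.2331,0.2344]$. As $\varphi(1.04)<0.2323$ and $\varphi(1.03)>0.2347$, it determines $b\in(1.03,1.04)$ continuously in $c$.

At $c=1.28$, we have $2\sigma b<1.04$ and $1+\sigma^2/4-\ell^2>1.06$. At $c=1.30$, we have $2\sigma b>1.09$ and $1+\sigma^2/4-\ell^2<1.08$. The intermediate value theorem gives \eqref{eq:E3}.

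Finally, $\Pr(|Z|>1.04)>0.2983$ and $\Pr(|Z|>1.03)<0.3031$. Together with \eqref{eq:Hbounds}, this gives $0.307<\rho_2<0.316$. \qed

\subsubsection{Proof of Theorem~\ref{thm:second}}\label{proof:second}

Split the half-line into
$$
I:=[0,b]\setminus H\qquad\text{and}\qquad O:=H\cup(b,\infty).
$$
The extremal adversary will leave an entry $Z$ unchanged exactly when $|Z|\in I$. The last assertion of the theorem follows from (i), (ii) and Proposition~\ref{prop:weak}.

\medskip
\emph{Proof of (i).} Each $P_y$ has Gaussian mean zero. For all $y$ and $z$, we have $P_y(z)\ge-U(z)$ and $P_z(z)=V(z)$. Hence $P_y(z)+\Psi(z)\ge0$ and $P_z(z)+\Psi(z)\ge\lambda$, which is \eqref{eq:minorant}.

To compute the level, note that for $z\ge0$,
$$
U(z)+V(z)=\begin{cases}
1+\sigma^2/4-(z-\sigma/2)^2,&z\le1/c,\\
2\sigma z,&1/c\le z\le c,\\
z^2+\sigma z-1,&z\ge c.
\end{cases}
$$
By \eqref{eq:E3}, $U+V\le\lambda$ on $I$ and $U+V\ge\lambda$ on $O$. Thus $\Psi=\lambda-V$ on $I$ and $\Psi=U$ on $O$. It follows that
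\begin{align*}
\frac{\E\Psi(Z)-\lambda(1-\rho_2)}2&=\int_OU\varphi-\int_IV\varphi\\
&=\sigma\Big(\int_{H\cup[b,c]}z\varphi-\int_{1/c}^bz\varphi\Big)+\int_{H\cup[1/c,c]}(1-z^2)\varphi .
\end{align*}
This vanishes by \eqref{eq:E1} and \eqref{eq:E2}.

\medskip
\emph{Proof of (ii).} We use the following form of Strassen's theorem \cite{Str65}; see also \cite[Section~4.A]{SS07}. If $X$ and $X'$ are integrable real random variables with $\E(t-X)_+\ge\E(t-X')_+$ for all $t\in\R$, then they can be coupled so that $\E[X\mid X']\le X'$.

\medskip
\emph{Step 1: a family of inequalities.} We claim that, for all $t\le3/2$,
\begin{equation}\label{eq:Delta}
\Delta(t):=\int_O(tz+1-z^2)_+\varphi-\int_I(tz+z^2-1)_+\varphi\ \ge0 .
\end{equation}
Let $t_0:=b-1/b<0.08$, and note that $tz+z^2-1=z(t+z-1/z)$.

If $t\le-t_0$, the second integral in \eqref{eq:Delta} is zero.

If $|t|\le t_0$, then $(tz+z^2-1)_+$ vanishes for $0\le z<1/b$ and is at most $2t_0z$ on $[1/b,b]$. Since $z\varphi(z)\le\varphi(1)<1/4$, the second integral is at most $t_0^2/2<0.0032$. By \eqref{eq:Hbounds}, the first one is at least $\int_H(1-z^2-t_0z)\varphi>0.004$.

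If $t_0\le t\le3/2$, write $t=a-1/a$ with $a=a(t)\in[b,2]$. Then
$$
\Delta(t)\ge L(t):=\int_{H\cup[b,a]}(tz+1-z^2)\varphi-\int_{1/a}^b(tz+z^2-1)\varphi .
$$
The integrands vanish at the moving endpoints $a$ and $1/a$, so
$$
L'(t)=\int_Hz\varphi+2\varphi(b)-S(a(t)).
$$
By Lemma~\ref{lem:monotone}, $L$ is convex on $[t_0,3/2]$. At $t=\sigma$ we have $a=c$. There, $L'(\sigma)=0$ by \eqref{eq:E12}, and $L(\sigma)=0$ by the computation in (i). Hence $L\ge0$, and \eqref{eq:Delta} is proved.

\medskip
\emph{Step 2: matching corrupted values to clean ones.} We have
$$
\int_Hz\varphi<\int_Iz\varphi\le\varphi(0)-\varphi(b)<0.17<\varphi(b)-\varphi(2).
$$
So there is $b'\in(b,2)$ such that $O':=H\cup(b,b']$ satisfies $\int_{O'}z\varphi=\int_Iz\varphi=:\mu$. Let $\zeta$ and $\zeta'$ have density $z\varphi(z)/\mu$ on $O'$ and on $I$, respectively. The variables $X:=\zeta-1/\zeta$ and $X':=1/\zeta'-\zeta'$ are integrable.

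For $t\le b'-1/b'$, the first integrand in \eqref{eq:Delta} vanishes beyond $b'$. Therefore
$$
\E(t-X)_+-\E(t-X')_+=\Delta(t)/\mu\ge0 .
$$
For larger $t$, the function $\E(t-X)_+$ has slope one, while $\E(t-X')_+$ has slope at most one. So the inequality holds for all $t$, and Strassen's theorem applies.

Since $z\mapsto z-1/z$ is injective on $(0,\infty)$, we obtain a coupling of $\zeta$ and $\zeta'$. Let $k_y$ be the law of $\zeta$ given $\zeta'=y$, and define the measure $\pi_y(dz):=(y/z)\,k_y(dz)$ on $O'$. Then
\begin{equation}\label{eq:piy}
\int z\,d\pi_y=y,\qquad\int(z^2-1)\,d\pi_y\le1-y^2
\end{equation}
for almost every $y\in I$. Moreover, the measure $\int_I\pi_y\,\varphi(y)\,dy$ has density $\varphi$ on $O'$.

\medskip
\emph{Step 3: using the tail to correct the second moment.} Let $\delta(y):=1-y^2-\int(z^2-1)\,d\pi_y\ge0$. Then
$$
\int_I\delta\varphi=\int_0^{b'}(1-z^2)\varphi=b'\varphi(b')=\int_{b'}^\infty(z^2-1)\varphi .
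$$
Define
$$
\tilde\pi_y(dz):=\pi_y(dz)+\frac{\delta(y)}{b'\varphi(b')}\mathbf 1_{\{z>b'\}}\varphi(z)\,dz .
$$
The measure $\int_I\tilde\pi_y\,\varphi(y)\,dy$ has density $\varphi$ on $O$, and \eqref{eq:piy} gives
\begin{equation}\label{eq:pitilde}
\mu_y:=\int z\,d\tilde\pi_y\ge y,\qquad\int(z^2-1)\,d\tilde\pi_y=1-y^2 .
\end{equation}

\medskip
\emph{Step 4: choosing the signs.} Give $(|Y|,|Z|)$ the law
$$
2\varphi(y)\mathbf 1_I(y)\,dy\;\big(\mathrm{Dirac}_y+\tilde\pi_y\big)(dz).
$$
Its second marginal has density $2\varphi$ on $I\cup O$, so it is a probability measure. Its first marginal has a density as well. Let $\sign(Y)$ be uniform and independent of $(|Y|,|Z|)$. If $|Z|\in I$, set $Z:=Y$. Otherwise, set $Z:=\omega\sign(Y)|Z|$, where $\omega\in\{\pm1\}$ has conditional mean $-|Y|/\mu_{|Y|}\in[-1,0]$ given $(Y,|Z|)$.

The sign of $Z$ is uniform given $|Z|$, so $Z\sim N(0,1)$. We have $Y\ne Z$ exactly when $|Z|\in O$, which has probability $\rho_2$. Finally, condition on $Y$ and write $y=|Y|$. Up to the normalizing factor $1+\tilde\pi_y(O)$, \eqref{eq:pitilde} shows that the conditional means of $\sign(Y)Z$ and of $Z^2-1$ are
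$$
y-\frac y{\mu_y}\,\mu_y=0\qquad\text{and}\qquad(y^2-1)+(1-y^2)=0 .
$$
Hence the pair is $2$-blind. \qed

\subsection{Proofs of Section~\ref{sec:landscape}}

\subsubsection{Proof of Proposition~\ref{prop:gauss}}\label{proof:gauss}

We use two standard facts \cite{DS01}. An $L$-Lipschitz function of a standard Gaussian vector exceeds its mean by $t$ with probability at most $e^{-t^2/(2L^2)}$. All singular values of $G$ lie within $\sqrt n+t$ of $\sqrt m$ with probability at least $1-2e^{-t^2/2}$.

Let $k\le n$, $p\in\{1,2\}$ and $t\in(0,1)$, and let $f\colon\R^k\to[0,\infty)$ be $1$-Lipschitz. Write $\|f\|_p$ for its $L^p$ norm under the standard Gaussian measure. For a $k$-frame $W$, set
$$
\Theta(G,W):=\Big(\frac1m\sum_if(W^Tg_i)^p\Big)^{1/p}.
$$
Then
\begin{equation}\label{eq:Lip}
|\Theta(G,W)-\Theta(G',W')|\le\|GW-G'W'\|_F/\sqrt m .
\end{equation}
For fixed $W$, the function $\Theta(\cdot,W)$ is thus $m^{-1/2}$-Lipschitz, and its mean is at most $\|f\|_p$.

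The set of $k$-frames has a $t$-net in Frobenius norm with at most $(3\sqrt k/t)^{nk}$ elements. Suppose that $m\ge Cnkt^{-2}\log(3\sqrt k/t)$. Then, with probability at least $1-3e^{-mt^2/(8k)}$, we have $\Theta(G,\cdot)\le\|f\|_p+t$ on the net, and all singular values of $G/\sqrt m$ lie within $t/\sqrt k$ of one. On this event $\|G\|\le2\sqrt m$, and \eqref{eq:Lip} gives $\Theta(G,W)\le\|f\|_p+3t$ for all $W$.

The matrix $G'=\sqrt m\,G(G^TG)^{-1/2}$ satisfies $\|G-G'\|\le t\sqrt{m/k}$ on the same event. Hence
$$
\Theta(G',W)\le\|f\|_p+4t\qquad\text{for all }W .
$$
Every other matrix $G'$ in the statement is obtained from this one by an orthogonal change of basis in $\R^n$, which preserves the bound.

Property \ref{A1} is now clear. For the other three, we make the following choices.
\begin{itemize}
\item For \ref{A2}, take $k=p=1$, $f=\Psi/4$ and $t=\gamma/64$, and use Theorem~\ref{thm:second}(i).
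\item For \ref{A3}, take $k=p=1$, $f(z)=(1/4-|z|)_+$ and $t=1/1000$. Here $\|f\|_1\le\varphi(0)/16$. So the fraction of indices with $|\ip{g_i}u|\le1/8$ is at most $8(\varphi(0)/16+4t)<1/4$.
\item For \ref{A4}, take $k=R$, $p=2$, $f(z)=\big|\|z\|-\sqrt R\big|$ and $t=1/8$. Since $f(z)^2\le(\|z\|^2-R)^2/R$, we have $\|f\|_2\le\sqrt2$, and $\sqrt2+4t<2$.
\end{itemize}
In each case, the condition on $m$ and the failure probability are within the stated bounds. \qed

\subsubsection{Proof of Theorem~\ref{thm:landscape}}\label{proof:landscape}

\emph{Proof of (i).} Let $z_i:=\ip{g_i}{u^*}$ and $p_i:=P_{r_i/s}(z_i)$. If $i$ is clean, then $|r_i/d-z_i|\le\eta$. We claim that, in this case,
\begin{equation}\label{eq:robust}
p_i\ge V(z_i)-5\eta .
\end{equation}
Recall that $i\in T$ means $|r_i|/d>s/(cd)$, and that $1/c\le s/(cd)\le1/c+\eta$. There are three cases.
\begin{itemize}
\item If $|z_i|>1/c+2\eta$, then $i\in T$ and $\sign(r_i)=\sign(z_i)$, so $p_i=V(z_i)$.
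\item If $|z_i|<1/c-2\eta$, then $i\notin T$, so $p_i=0=V(z_i)$.
\item Otherwise, we still have $\sign(r_i)=\sign(z_i)$. Each of $p_i$ and $V(z_i)$ equals either $0$ or $z_i^2+\sigma|z_i|-1=(|z_i|-1/c)(|z_i|+c)$. This last number is at most $5\eta$ in absolute value.
\end{itemize}
This proves \eqref{eq:robust}. Since $\Psi\ge\lambda-V$, every clean index has $B_\Psi(r_i/s,z_i)\le5\eta$. There are at most $\rho m$ other indices, and for them $B_\Psi\le\lambda$ by \eqref{eq:minorant}. Averaging gives (i).

\medskip
\emph{Proof of (ii).} By \eqref{eq:quadratic}, \eqref{eq:constants} and $\lambda>1$,
\begin{equation}\label{eq:signal}
\sigma\ip vu+u^TMu\ge\lambda\gamma-\frac\gamma4-5\eta\ge\frac\gamma2 .
\end{equation}
Assumption~\ref{ass:G}\ref{A1} gives $\|v\|\le2$ and $M\preccurlyeq4\,\Id$.

Suppose that $n>R$, and let $W=(w_1,\dots,w_R)$. By the Cauchy--Schwarz inequality and items \ref{A4} and \ref{A1} of Assumption~\ref{ass:G},
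\begin{align*}
\operatorname{tr}(W^TMW)&\le\frac1m\sum_{i=1}^m\big|\|W^Tg_i\|^2-R\big|\\
&\le\Big(\frac1m\sum_i(\|W^Tg_i\|-\sqrt R)^2\Big)^{1/2}\Big(\frac1m\sum_i(\|W^Tg_i\|+\sqrt R)^2\Big)^{1/2}\le6\sqrt R .
\end{align*}
So the $R$-th largest eigenvalue of $M$ is at most $6/\sqrt R\le\gamma/4$, whatever the set $T$ is. Consequently,
$$
u^TMu\le4\sum_{j\le\min\{R,n\}}\ip{w_j}u^2+\frac\gamma4 .
$$
This bound also holds when $n\le R$, because the $w_j$ then form a basis.

Let $\kappa_0:=\max_{w\in\cW(x,s)}\ip wu\in[0,1]$. From \eqref{eq:signal} and $\sigma<1$, we get
$$
\frac\gamma4\le2\kappa_0+4R\kappa_0^2\le6R\kappa_0,
$$
that is, $\kappa_0\ge\kappa$.

\medskip
Finally, by (i) and (ii), some $w\in\cW(x,s)$ has $\ip w{u^*}\ge\kappa$. For this $w$,
$$
\|x+\kappa sw-x^*\|^2\le d^2-\kappa^2s(2d-s)\le d^2-\kappa^2(1-\eta^2)d^2,
$$
which implies \eqref{eq:progress}. \qed

\subsection{Proofs of Section~\ref{sec:truth}}

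\subsubsection{Proof of Theorem~\ref{thm:hard}}\label{proof:hard}

Let $(h_j)_{j\ge0}$ be the orthonormal Hermite polynomials, and set $a_j(y):=\E[h_j(Z)\mid Y=y]$. Then $a_0=1$, and $a_1=a_2=0$ because the pair is $2$-blind. Jensen's inequality gives $\E a_j(Y)^2\le1$ for all $j$.

Under $\PP$, the vector $y$ has the same law as under $\QQ$, and it is independent of $u:=x^*$. Given $(u,y)$, the rows $g_i$ are independent. The component of $g_i$ along $u$ has the law of $Z$ given $Y=y_i$, and its projection on $u^\perp$ is an independent standard Gaussian vector. Let $p$ be a polynomial on $\R^n$. Integrating over $u^\perp$ and expanding the result in Hermite polynomials, we get
$$
\E_\PP[p(g_i)\mid u,y]=\sum_ja_j(y_i)\,\E_{g\sim N(0,\Id)}\big[p(g)h_j(\ip gu)\big].
$$
We apply this to each row. For a multi-index $j=(j_1,\dots,j_m)$ with $|j|:=\sum_ij_i>D$, the product $\prod_ih_{j_i}(\ip{g_i}u)$ is orthogonal to all polynomials of degree at most $D$. Therefore $\E_\PP f=\E_\QQ[f\Lambda]$, where
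$$
\Lambda:=\E_u\sum_{|j|\le D}\ \prod_{i=1}^ma_{j_i}(y_i)\,h_{j_i}(\ip{g_i}u).
$$
As $\E_\QQ\Lambda=1$, the Cauchy--Schwarz inequality reduces the theorem to the bound $\Var_\QQ\Lambda\le2\theta^4$.

Let $u'$ be an independent copy of $u$. For a standard Gaussian vector $g$, the mean of $h_k(\ip gu)h_l(\ip g{u'})$ is $\ip u{u'}^k$ if $k=l$, and zero otherwise. The odd moments of $\ip u{u'}$ vanish, and the even ones satisfy $\E\ip u{u'}^k\le(k/n)^{k/2}$. Hence
$$
\Var_\QQ\Lambda=\sum_{1\le|j|\le D}\E\ip u{u'}^{|j|}\prod_{i=1}^m\E a_{j_i}(Y)^2\le\sum_{k=4}^DN_k\Big(\frac kn\Big)^{k/2},
$$
where $N_k$ counts the multi-indices with $|j|=k$ and no entry equal to $1$ or $2$.

The hypotheses imply $D\le n\le m$. For $k\le D$, let $t:=\frac12(k/m)^{1/3}\le\frac12$. Then
$$
N_k\le t^{-k}\Big(1+\frac{t^3}{1-t}\Big)^m\le t^{-k}e^{2mt^3}=(2e^{1/4})^k\Big(\frac mk\Big)^{k/3}\le3^k\Big(\frac mk\Big)^{k/3}.
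$$
The $k$-th term of the sum is thus at most $(3m^{1/3}k^{1/6}n^{-1/2})^k\le\theta^k$. Since $\theta\le1/2$, we conclude that $\Var_\QQ\Lambda\le\sum_{k\ge4}\theta^k\le2\theta^4$. \qed

\end{document}
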